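\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem*{prob}{The weak PAC problem for algebraic fields}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{notn}[subsection]{Notation}
\newtheorem{cont}[subsection]{Contents}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\q}{\mathfrak q}

\begin{document}
\title{Curve-excluding fields of algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct an algebraic extension of $\Q$ which is weakly PAC but not PAC. More precisely, for suitable curves $C$ of arbitrarily large genus we find a field of algebraic numbers over which a smooth variety has a rational point exactly when it does not dominate $C$. It follows that the theory of curve-excluding fields of Johnson and Ye has algebraic models, some of them decidable. The main step is a specialization theorem for the cohomology of Tate modules, which lets us adjoin a point of a given variety to a number field without destroying a Brauer--Manin obstruction.
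\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a field of characteristic zero, with algebraic closure $\overline F$ and absolute Galois group $\Gamma_F$. A variety over $F$ will mean a geometrically integral separated scheme of finite type, and a curve will mean a smooth projective variety of dimension one. The field $F$ is pseudo algebraically closed, or PAC, if every variety over $F$ has a rational point. Following Geyer and Jarden (see \cite{GJ}, and also section 4 of \cite{Cl}) we call $F$ weakly PAC if this holds for the varieties which become birational over $\overline F$ to a projective space or to an abelian variety. Over such a field every torsor under an abelian variety is trivial, and Geyer and Jarden showed that all of its Henselian closures at non-trivial valuations are algebraically closed. They also constructed a weakly PAC field which is not PAC.

Their method is to fix a curve $C$ of genus at least two without rational points, and to adjoin again and again the function fields of varieties which do not map to $C$. It was developed further by Srinivasan \cite{Sr}, and by Johnson and Ye \cite{JY}, who proved that the theory of fields over which $C$ has no point admits a model companion $C\mathrm{XF}$. The method produces fields of infinite transcendence degree, so it says nothing about the following question.

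\begin{prob}
Is every weakly PAC algebraic extension of $\Q$ a PAC field?
\end{prob}

A counterexample has to satisfy more than is required in Problem 36.2.2(b) of \cite{FJ}, recently discussed in \cite{So}. That problem only asks for an infinite field of finite transcendence degree, neither formally real nor PAC, whose Henselian closures are separably closed. We will show that the answer is negative, and that it remains negative if we also require points on all curves up to a given genus. Recall that $F$ is large if every curve with an $F$-rational point has infinitely many.

\begin{thm}\label{main1}
For every $g\geq1$ there is an algebraic extension $F$ of $\Q$ which is not PAC, but over which the rational points are Zariski dense on each of the following:
\begin{enumerate}
\item[$(i)$] every variety which is birational over $\overline F$ to a rationally connected variety or to an abelian variety,
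\item[$(ii)$] every smooth projective variety $Y$ with $\dim H^0(Y,\Omega^1)\leq g$, and in particular every curve of genus at most $g$.
\end{enumerate}
Moreover $F$ is large, and every variety over $F$ has a zero-cycle of degree one.
\end{thm}

In fact we can say exactly which smooth varieties have points over our field. This requires some notation. For an abelian variety $J$ let $TJ=\varprojlim J[n]$ be its full Tate module, and for every extension $L$ of the ground field let $\delta:J(L)\to H^1(L,TJ)$ be the Kummer map.

\begin{defn}\label{obs}
Let $K$ be a number field and let $C$ be a curve over $K$ of genus at least two such that $\Pic^1_C(K)\neq\emptyset$. We use a point of $\Pic^1_C$ to embed $C$ in its Jacobian $J$. We say that $C$ is \emph{obstructed} over a finite extension $L$ of $K$ if there is no class $c\in H^1(L,TJ)$ whose localization $c_w$ lies in $\delta(C(L_w))$ for every finite place $w$ of $L$.
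\end{defn}

An obstructed curve has no rational point, and a curve without points over some non-archimedean completion is obstructed. When $L$ is totally imaginary, $C$ is obstructed over $L$ if and only if its Brauer--Manin set is empty (see sections 6 and 7 of \cite{St}).

\begin{thm}\label{main2}
Assume that $C$ is obstructed over $K$. Then there is an algebraic extension $F$ of $K$ such that $C(F)=\emptyset$, and every variety $Y$ over $F$ either admits a dominant rational map to $C$ defined over $F$, or has a Zariski dense set of $F$-rational points.
\end{thm}

By the Lang--Nishimura lemma a variety of the first kind has no smooth $F$-rational point, so nothing more can be asked. The field $F$ is a model of $C\mathrm{XF}$ (see Proposition \ref{ec}), and we will deduce that the field in Theorem \ref{main1} can be chosen to have a decidable first-order theory (see Theorem \ref{dec}). We do not know how to replace the hypothesis on $C$ by $C(K)=\emptyset$.

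We obtain $F$ by iterating the next result, which allows us to use an algebraic point of a variety in place of its generic point.

\begin{thm}\label{main3}
Assume that $C$ is obstructed over $K$, and let $U$ be a variety over $K$ which admits no dominant rational map to $C$ over $K$. Then there is a finite extension $L$ of $K$ such that $U(L)\neq\emptyset$ and $C$ is obstructed over $L$.
\end{thm}

The closest earlier result known to us is the Diophantine stability theorem of Mazur and Rubin \cite{MR}. Under suitable hypotheses it provides many cyclic extensions over which a curve gains no new point, but it does not make a second variety acquire one. The comparison between generic and closed points is also the subject of the questions on arithmetic surjectivity in \cite{GHMS}.

The difficulty in Theorem \ref{main3} is that we have no control over the rank of $J(L)$. We will only control the image of $H^1(L,TJ)$ at a few selected places, modulo a given integer. The precise statement holds for every abelian variety.

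\begin{thm}\label{main4}
Let $Y$ be a curve and let $J$ be an abelian variety over a number field $K$, and let $n\geq1$. For $i=1,\ldots,r$ let $v_i$ be a finite place of $K$, let $F_i$ be a finite extension of $K_{v_i}$ and let $y_i\in Y(F_i)$. Then there are a finite extension $L$ of $K$, a point $y\in Y(L)$, distinct places $w_i|v_i$ of $L$ and $K_{v_i}$-isomorphisms $L_{w_i}\cong F_i$ such that:
\begin{enumerate}
\item[$(i)$] the image of $y$ in $Y(F_i)$ is as close to $y_i$ as we wish,
\item[$(ii)$] for every $c\in H^1(L,TJ)$ there is an $s\in H^1(Y,TJ)$ such that $c_{w_i}$ and $s(y_i)$ have the same image in $H^1(F_i,J[n])$ for all $i$.
\end{enumerate}
\end{thm}

The $v_i$ need not be distinct. Property $(ii)$ will follow from the reciprocity law once $L$ carries enough classes, with coefficients in the torsion of the dual abelian variety $J^\vee$, which contribute to it only at the $w_i$. Poitou--Tate duality supplies such classes over a first number field, but they ramify at auxiliary primes. For each of these primes we construct another number field, with a class having the same localization at one place and contributing nowhere else. We then realize all these fields as closed points of one curve, and move a suitable sum of them to a single closed point in such a way that the unwanted localizations cancel.

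Several of the techniques are borrowed. Moving a divisor in a linear system subject to local conditions goes back to Moret-Bailly \cite{MB}, and the passage to a curve on which given local zero-cycles become divisible is taken from Wittenberg's work \cite{Wi}. Auxiliary split primes are used as in the method of Scholz and Reichardt. The idea of recovering a map of curves from its $p$-adically defined effect on differentials is found in Mochizuki's paper \cite{Mo}.

\begin{cont}
The second section collects some facts about the cohomology of Tate modules. In the third section we move closed points on a curve equipped with a torsor, and in the fourth we construct the curves to which this will be applied. The fifth section produces cohomology classes ramified at a single place. These tools are combined in the sixth section to prove Theorem \ref{main4}. In the seventh section we study the classes in $H^1(Y,TJ)$ all of whose local values lie on $C$. Theorems \ref{main1}, \ref{main2} and \ref{main3} are proved in the eighth section, and the ninth contains the decidable example.
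\end{cont}

\section{Cohomology with coefficients in the Tate module}

\begin{notn}
Let $K$ be a number field, let $J$ be an abelian variety over $K$, and let $Y$ be a curve over $K$ with Jacobian $A$. By a local field we mean a finite extension of the completion of $K$ at a finite place. For a $K$-scheme $X$ we put $H^1(X,TJ)=\varprojlim H^1(X,J[n])$, using \'etale cohomology. The image of a class in $H^1(X,J[n])$ is its reduction modulo $n$, and $s(y)$ denotes the pull-back of a class $s$ to a point $y$. A Galois cohomology class is unramified at a place if its restriction to the inertia group is zero. If $F$ is a local field, then $J(F)$ is a profinite group with finite torsion subgroup, and $\delta:J(F)\to H^1(F,TJ)$ is injective, continuous and $\widehat\Z$-linear.
\end{notn}

\begin{lemma}\label{basic}
The following hold.
\begin{enumerate}
\item[$(i)$] Let $L$ be a finite extension of $K$ and let $c\in H^1(L,TJ)$. Then $c$ modulo $n$ is unramified at every finite place $w\nmid n$ where $J$ has good reduction.
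\item[$(ii)$] For every finite Galois extension $F'/F$ of local fields the restriction map $H^1(F,TJ)\to H^1(F',TJ)$ is injective.
\item[$(iii)$] For every extension $k$ of $K$ there is an exact sequence
$$0\to H^1(k,TJ)\to H^1(Y_k,TJ)\to\Hom_{\Gamma_k}(TA,TJ).$$
\item[$(iv)$] The group $H^1(Y,TJ)$ is a product, over all primes $\ell$, of finitely generated $\Z_\ell$-modules. In particular it is compact.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\ell|n$ the restriction of the $\ell$-component of $c$ to the inertia group at $w$ is a Frobenius-equivariant map $\Z_\ell(1)\to T_\ell J$. It is zero by the Weil bounds, which gives $(i)$. Claim $(ii)$ follows from the inflation-restriction sequence, as $TJ$ has no non-zero $\Gamma_{F'}$-invariants. Claim $(iii)$ is the inflation-restriction sequence for $\pi_1(Y_k)\to\Gamma_k$, because the abelianization of $\pi_1(Y_{\overline k})$ is $TA$. By $(i)$ all classes in $H^1(K,T_\ell J)$ are unramified outside a fixed finite set of places, so this $\Z_\ell$-module is finitely generated. Hence $(iv)$ follows from $(iii)$.
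\end{proof}

We call the image of $s\in H^1(Y,TJ)$ in $\Hom_{\Gamma_K}(TA,TJ)$ its \emph{geometric part}. By Faltings's theorem \cite{Fa} the latter group is $\Hom_K(A,J)\otimes\widehat\Z$. So the geometric part induces a homomorphism of profinite groups $A(F)\to J(F)$ for every local field $F$, compatibly with extensions of $F$.

\begin{lemma}\label{difference}
Let $\phi$ be the geometric part of $s\in H^1(Y,TJ)$. For every local field $F$ and all $y,y'\in Y(F)$ we have
$$s(y)-s(y')=\delta(\phi([y-y'])).$$
\end{lemma}

\begin{proof}
Pulling back the multiplication maps of $A$ along the Abel--Jacobi map based at $y'$ we get a class $u\in H^1(Y_F,TA)$. Its geometric part is the identity, and $u(y)=\delta([y-y'])$. By part $(iii)$ of Lemma \ref{basic} the class $s-\phi_*u$ is constant, and its value at $y'$ is $s(y')$. Finally $\phi_*\circ\delta=\delta\circ\phi$ by $\widehat\Z$-linearity.
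\end{proof}

\section{Moving closed points on a curve}

\begin{defn}
Let $X$ be a curve over a field $k$ of characteristic zero, let $M$ be a finite $\Gamma_k$-module of order $N$, and let $\beta\in H^1(X,M)$. A closed point $z$ of $X$ is \emph{neutral} if $\beta(z)=0$ in $H^1(k(z),M)$.
\end{defn}

\begin{lemma}\label{neutral}
If $h$ is a divisor on $X$ of sufficiently large degree, then $Nh$ is linearly equivalent to a reduced effective divisor which consists of neutral points and avoids any given finite set.
\end{lemma}

\begin{proof}
Let $\pi:\mathcal T\to X$ be a torsor representing $\beta$. It is finite \'etale of degree $N$, and $\pi^*h$ is very ample when $\deg h$ is large. Vanishing at two distinct geometric points of one fibre of $\pi$, or doubly at one point, imposes two independent conditions on sections of $\mathcal O(\pi^*h)$, and these configurations form a family of dimension one. So there is a section over $k$ whose divisor $D'$ is reduced, maps isomorphically onto its image, and avoids the inverse image of the given finite set. The torsor has a section over $\pi_*D'$, and $\pi_*D'\sim\pi_*\pi^*h=Nh$.
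\end{proof}

\begin{defn}
Let $k_v$ be a completion of a number field and let $W$ be a variety over $k_v$. Let $\xi=P_1+\cdots+P_d$ be an effective zero-cycle on $W$, with repetitions allowed, and let $F_a$ be the residue field of $P_a$. We say that $P_1'+\cdots+P_d'$ is \emph{close} to $\xi$ if the residue field of each $P'_a$ can be identified with $F_a$ so that the resulting point of $W(F_a)$ is close to $P_a$. Convergence of effective zero-cycles is understood in the same sense.
\end{defn}

We will often use two consequences of the inverse function theorem. The members of a linear system on a curve which are near a reduced member are close to it in the sense above. Moreover, for every finite extension $F$ of $k_v$, the evaluation of a class in $H^1(W,M)$ is a locally constant map $W(F)\to H^1(F,M)$.

\begin{prop}\label{move}
Let $X,M$ and $\beta$ be as above, with $k$ a number field, and let $V$ be a finite set of places of $k$. Let $D$ be an effective divisor on $X$ such that the value of $\beta$ at each point of $D$ is unramified at all finite places not above $V$. For every $v\in V$ let $D_v$ be a reduced effective divisor on $X_{k_v}$ such that
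$$[D-D_v]\in N\Pic(X_{k_v}).$$
Then there are effective divisors $R_v$ consisting of neutral points, with $D_v+R_v$ reduced, for which the following holds. There are closed points $z\in X$ such that $z\otimes k_v$ is arbitrarily close to $D_v+R_v$ for every $v\in V$, and $\beta(z)$ is unramified at all finite places not above $V$. Given a connected finite \'etale cover $X'\to X$, we may also require its fibre over $z$ to be connected.
\end{prop}

\begin{proof}
Write $D-D_v\sim Nh_v$ and choose a divisor $h$ on $X$ of large degree. By Lemma \ref{neutral} we have $Nh\sim H$ over $k$ and $N(h+h_v)\sim R_v$ over $k_v$, where $H$ and $R_v$ are reduced effective divisors consisting of neutral points and $R_v$ is disjoint from $D_v$. Put $D_0=D+H$. Then $D_v+R_v$ is a $k_v$-point of the base point free linear system $|D_0|$. By weak approximation there is a $k$-rational member $D_1$ which is disjoint from $D_0$ and is close to $D_v+R_v$ for every $v\in V$. Let $f:X\to\PP^1$ be a function with divisor $D_1-D_0$.

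Choose a finite set $V'\supseteq V$ outside of which $X$ has a smooth proper model to which $\beta$ extends as a finite \'etale torsor. By properness the value of $\beta$ at any closed point is unramified at the finite places not above $V'$. By Hilbert's irreducibility theorem with weak approximation (see section 3.5 of \cite{Se}) there is a $t\in k$, close to $0$ at $V$ and close to $\infty$ at $V'-V$, over which the fibre of $X'\to\PP^1$ is the spectrum of a field. Let $z=f^{-1}(t)$.

It remains to consider a finite place $v\in V'-V$. The base change of $f$ to the Henselization of $\PP^1_{k_v}$ at $\infty$ is the disjoint union of the Henselizations of $X_{k_v}$ at the points $P$ of $D_0\otimes k_v$. Each of these is a scheme over $k_v(P)$, on which $\beta$ is the constant class $\beta(P)$. This description already holds over an \'etale neighbourhood of $\infty$ with a rational point above $\infty$, and $t$ lifts to that neighbourhood if it is close enough to $\infty$. So every localization of $\beta(z)$ above $v$ is the restriction of some $\beta(P)$ to a finite extension of $k_v(P)$. The classes $\beta(P)$ are unramified, hence so are their restrictions.
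\end{proof}

\section{A geometric construction}

\begin{notn}\label{GS}
We recall the Godeaux--Serre construction. Let $K$ be a number field and let $M\neq0$ be a finite $\Gamma_K$-module, considered as a group scheme. Let $R$ be the sum of two copies of its regular representation and let $Z=\PP(R)/M$. The action of $M$ on $\PP(R)$ is free outside a closed subset of codimension at least two. The quotient of the free locus is a smooth open subset $Z^\circ\subseteq Z$, whose complement has codimension at least two. The quotient map over $Z^\circ$ is an $M$-torsor, whose class we denote by $\tau\in H^1(Z^\circ,M)$.

Let $E$ be an extension of $K$ and let $\beta\in H^1(E,M)$. The points $z\in Z^\circ(E)$ with $\tau(z)=\beta$ are the images of the $E$-points of the twist of this torsor by $\beta$ (see section 2.2 of \cite{Sk}). Since $M$ acts linearly on $R$, the twist is an open subset of a projective space over $E$. Weak approximation on this projective space gives the following.
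\end{notn}

\begin{lemma}\label{approx}
Let $E$ be a finite extension of $K$ and let $\beta\in H^1(E,M)$. For finitely many places $w$ of $E$ let $z_w\in Z^\circ(E_w)$ be a point with $\tau(z_w)=\beta_w$. Then there is a $z\in Z^\circ(E)$ arbitrarily close to the $z_w$ with $\tau(z)=\beta$.\qed
\end{lemma}

\begin{prop}\label{curve}
Let $W$ be a projective variety over $K$ of dimension $e\geq2$, and let $W^\circ$ be a smooth open subset whose complement has codimension at least two. Let $N\geq1$, let $V$ be a finite set of finite places of $K$, and let $\xi_1,\xi_2,\ldots$ be reduced finite subschemes of $W^\circ$ of the same degree $d$. Assume that for every $q\in V$ the cycles $\xi_j\otimes K_q$ converge to a cycle
$$2\sum_aP_{q,a}+\rho_q$$
on $W^\circ_{K_q}$, where the $P_{q,a}$ are rational points and $\sum_aP_{q,a}+\rho_q$ is reduced. Let $P_{q,a,j}$ and $P'_{q,a,j}$ be the two points of $\xi_j\otimes K_q$ which tend to $P_{q,a}$. Then for infinitely many $j$ there is a curve $X\subseteq W^\circ$ over $K$ which contains $\xi_j$ and satisfies
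$$[P_{q,a,j}-P'_{q,a,j}]\in N\Pic(X_{K_q})\quad\text{for all $q$ and $a$.}$$
\end{prop}

\begin{proof}
The $K_q$-points of the Hilbert scheme of length two subschemes of $W$ form a compact space. So after passing to a subsequence we may assume that each $\xi_j\otimes K_q$ converges, in the Hilbert scheme of length $d$ subschemes, to a scheme $\eta_q$ which is the disjoint union of $\rho_q$ and of length two subschemes supported at the $P_{q,a}$.

Let $\mathcal L$ be a very ample line bundle on $W$ such that every subscheme of $W_{\overline K}$ of length at most $(e+1)d+1$ imposes independent conditions on its sections. The sections vanishing on $\eta_q$ have no other common zero. At each geometric point of $\eta_q$ their differentials fill the annihilator of the tangent space of $\eta_q$, which has dimension at least $e-1$. By Bertini's theorem a general $(e-1)$-tuple $\sigma_q$ of such sections over $K_q$ cuts out a smooth scheme of dimension one which does not meet $W-W^\circ$. Let $B$ be the open subset of the affine space $H^0(W,\mathcal L)^{e-1}$ consisting of the tuples which cut out a scheme with these properties, and let $\mathcal X\to B$ be the universal family. It is smooth and projective, and its fibres are geometrically connected by Theorem 3.3.3 of \cite{La}.

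The spaces of sections vanishing on a subscheme of length $d$ form a vector bundle over the Hilbert scheme. Hence, by weak approximation in vector spaces, there are $K$-rational tuples $\sigma_j$ vanishing on $\xi_j$ which converge to $\sigma_q$ for every $q\in V$. For large $j$ we have $\sigma_j\in B(K)$, and we let $X$ be the corresponding fibre of $\mathcal X$.

Let $\mathcal A\to B$ be the relative Jacobian. The classes $[P_{q,a,j}-P'_{q,a,j}]$ converge in $\mathcal A(K_q)$ to the origin of the fibre over $\sigma_q$. Multiplication by $N$ is \'etale on $\mathcal A$, so its image in $\mathcal A(K_q)$ is an open set containing the zero section. Therefore these classes are divisible by $N$ in the group of $K_q$-points of the Jacobian of $X$ when $j$ is large. This group is $\Pic^0(X_{K_q})$, because $P_{q,a,j}$ is a $K_q$-point of $X$.
\end{proof}

\section{Cohomology classes ramified at a single place}

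\begin{prop}\label{single}
Let $n\geq2$, let $k$ be a number field containing $\mu_{n^2}$, and let $M$ be a free $\Z/n^2\Z$-module of finite rank with trivial Galois action. Let $S$ be a finite set of places of $k$ containing the archimedean places and those dividing $n$. Let $\mathfrak p\notin S$ be a prime ideal generated by an element $\pi$ which is an $n^2$-th power in $k_v$ for every $v\in S$, and let $\gamma\in H^1(k_{\mathfrak p},M)$ satisfy $n\gamma=0$. Then there are a finite extension $k'$ of $k$, a place $\mathfrak P|\mathfrak p$ with $k'_{\mathfrak P}=k_{\mathfrak p}$, and a class $\beta\in H^1(k',M)$ which is equal to $\gamma$ at $\mathfrak P$, is zero at the places above $S$, and is unramified at all other places.
\end{prop}

\begin{proof}
By Kummer theory $H^1(E,M)=E^*\otimes\Hom(\mu_{n^2},M)$ for every extension $E$ of $k$. Choose a $u\in\mathcal O_k$ which is a primitive root modulo $\mathfrak p$ and is an $n^2$-th power in $k_v$ for every $v\in S$. The group $k_{\mathfrak p}^*/(k_{\mathfrak p}^*)^{n^2}$ is free over $\Z/n^2\Z$ with basis $\pi,u$. Since $n\gamma=0$ we can write
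$$\gamma=\pi^n\otimes a+u^n\otimes b,\qquad a,b\in\Hom(\mu_{n^2},M).$$
Let $R$ be a non-empty finite set of primes, disjoint from $S\cup\{\mathfrak p\}$, which contains the prime divisors of $u$. For $\mathfrak r\in R$ let $\varpi_{\mathfrak r}$ be a uniformizer. The three polynomials below have the same constant term. So by the Chinese remainder theorem there is a monic $g\in\mathcal O_k[t]$ of degree $n$, with $g(0)=(-\pi)^n$, which is close to
$$
\begin{array}{ll}
(t-\pi)^n&\text{at the finite places in $S$,}\\
(t-\pi)^n+\varpi_{\mathfrak r}t&\text{at each $\mathfrak r\in R$,}\\
(t-\pi^n)(t-1)^{n-1}&\text{at $\mathfrak p$.}
\end{array}
$$
The polynomial $g(t+\pi)$ is Eisenstein at each $\mathfrak r\in R$. So $g$ is irreducible, and the field $k'$ generated by a root $\theta$ is totally ramified of degree $n$ at these primes. Put
$$\beta=\theta\otimes a+u^n\otimes b.$$

At a finite place above $S$ the quotient $\theta/\pi$ is close to $1$, so $\theta$ is an $n^2$-th power there and $\beta$ vanishes. The archimedean places are complex. By Hensel's lemma $g$ has a root in $k_{\mathfrak p}$ close to $\pi^n$, and its other $\mathfrak p$-adic roots are units. The first root defines a place $\mathfrak P$ with $\beta_{\mathfrak P}=\gamma$. Because $\theta$ divides $\pi^n$, it is a unit at every other finite place. Finally the valuation of $u^n$ at every place of $k'$ is divisible by $n^2$, by the ramification at $R$. So $\beta$ is unramified at the remaining places.
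\end{proof}

\section{A specialization theorem for cohomology classes}

\begin{notn}\label{setup}
We keep the notation of Theorem \ref{main4}, and we may assume that $J\neq0$, $n\geq2$ and $r\geq1$. Fix a point $y_0\in Y(\overline K)$. Let $S$ be a finite set of places of $K$ containing the archimedean places, the $v_i$, the places dividing $n$, and those ramified in $K(y_0)$. We take $S$ so large that $J$ has good reduction outside $S$ and $Y$ has a smooth proper model $\mathcal Y$ over the ring $\mathcal O_S$ of $S$-integers. The group $H^1(\mathcal Y,J[n])$ is finite, being an extension of a subgroup of $H^1(Y_{\overline K},J[n])$ by $H^1(\mathcal O_S,J[n])$. Put
$$\Lambda=\{(s(y_i))_i\mid s\in H^1(\mathcal Y,J[n])\}\leq\bigoplus_iH^1(F_i,J[n]).$$
Let $b^{(1)},\ldots,b^{(m)}$, with $m\geq1$, generate the annihilator $\Lambda^\perp\leq\bigoplus_iH^1(F_i,J^\vee[n])$ of $\Lambda$ under local Tate duality. Set
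$$M=J^\vee[n^2]^m,\qquad N=|M|,$$
and let $b_i\in H^1(F_i,M)$ be the image of $(b_i^{(1)},\ldots,b_i^{(m)})$ under the map induced by the inclusion $J^\vee[n]\subseteq J^\vee[n^2]$.

Let $K'$ be the Galois closure of $K(y_0,J^\vee[n^2],\mu_{n^2})$ over $K$. Choose a Galois-stable modulus $\mathfrak m$ of $K'$, supported above $S$, such that every element congruent to $1$ modulo $\mathfrak m$ is an $n^2$-th power in each completion above $S$. Let $H$ be its ray class field, which is Galois over $K$. Let $Y_N\to Y_{K'}$ be the pull-back of multiplication by $N$ on the Jacobian of $Y$ along $y\mapsto[y-y_0]$. The covers $Y_H\to Y$ and $Y_N\to Y$ extend to finite \'etale covers of $\mathcal Y$. We fix a connected Galois cover $Y'\to Y$, with group $\Delta$, which splits both and also extends to a finite \'etale cover of $\mathcal Y$. The action of $\pi_1(\mathcal Y)$ on $J[n]$ factors through $\Delta$.
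\end{notn}

\begin{defn}
A \emph{marked point} is a triple $(E,x,\beta)$, where $E$ is a finite extension of $K$, $x\in Y(E)$ and $\beta\in H^1(E,M)$. Its \emph{component} at a place $w$ of $E$ is the triple $(E_w,x_w,\beta_w)$. We call $w$ \emph{harmless} if either $w$ lies above $S$ and $\beta_w=0$, or $w$ does not lie above $S$ and $\beta_w$ is unramified.
\end{defn}

\begin{lemma}\label{seed}
There are a marked point $(E,x,\beta)$ with $n\beta=0$, distinct places $w_1,\ldots,w_r$ of $E$, and a non-empty finite set $Q$ of places of $E$ not above $S$, such that:
\begin{enumerate}
\item[$(i)$] $E_{w_i}\cong F_i$, the point $x_{w_i}$ is as close to $y_i$ as we wish, and $\beta_{w_i}=b_i$,
\item[$(ii)$] if $\q\in Q$ lies above the place $q$ of $K$, then $E_\q=K_q$ and $x_\q$ lifts to $Y'(K_q)$,
\item[$(iii)$] all other places of $E$ are harmless.
\end{enumerate}
\end{lemma}

\begin{proof}
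Moving the $y_i$ slightly does not change $\Lambda$, so we may assume that they define distinct closed points of the curves $Y_{K_{v_i}}$, with residue fields $F_i$. Apply Proposition \ref{move} to $Y$ and $Y'$, with the zero module, with $D=0$, and with $D_v$ equal to the sum of the $y_i$ such that $v_i=v$. We get a closed point $x$, with residue field $E$, such that $\Gamma_E\to\Delta$ is surjective. It has places $w_i$ with $E_{w_i}\cong F_i$ at which $x$ is close to $y_i$. In particular we may assume that $s(x_{w_i})=s(y_i)$ for every $s\in H^1(\mathcal Y,J[n])$.

Let $S_E$ be the set of places of $E$ above $S$. For a set $\Sigma$ of places let $G_\Sigma$ be the Galois group of the maximal extension of $E$ unramified outside $\Sigma$. Let $\Gamma'$ be the kernel of $\Gamma_E\to\Delta$; it acts trivially on $J[n]$. Suppose that $c\in H^1(G_{S_E},J[n])$ has non-zero restriction to $\Gamma'$. By the Chebotarev density theorem there is a place $\q\notin S_E$ with $E_\q=K_q$, whose Frobenius lies in $\Gamma'$, and such that $c_\q\neq0$. Such a place satisfies $(ii)$. As $H^1(G_{S_E},J[n])$ is finite, there is a non-empty finite set $Q$ of places satisfying $(ii)$ such that every element of
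$$\mathcal H=\{c\in H^1(G_{S_E\cup Q},J[n])\mid c_\q=0\text{ for all }\q\in Q\}\leq H^1(G_{S_E},J[n])$$
vanishes on $\Gamma'$. So every element of $\mathcal H$ is inflated from $\Delta$, and hence is of the form $s(x)$ with $s\in H^1(\mathcal Y,J[n])$.

By Poitou--Tate duality (Theorem I.4.10 of \cite{Mi}) the images of $H^1(G_{S_E\cup Q},J[n])$ and $H^1(G_{S_E\cup Q},J^\vee[n])$ in the sums of the local groups over $S_E\cup Q$ are exact annihilators of each other. Therefore the image of the second group in $\bigoplus_{w\in S_E}H^1(E_w,J^\vee[n])$ is the annihilator of $\mathcal H$. Each $b^{(a)}$, extended by zero to the other places in $S_E$, annihilates $\mathcal H$ by the above. So it is the localization of some $\beta^{(a)}\in H^1(G_{S_E\cup Q},J^\vee[n])$. We take for $\beta$ the image of $(\beta^{(1)},\ldots,\beta^{(m)})$ in $H^1(E,M)$.
\end{proof}

Fix such a marked point, and let $V$ be the union of $S$ and the set of places of $K$ below $Q$.

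\begin{lemma}\label{fill}
For every $\q\in Q$ there is a sequence of marked points $(E_{\q,j},x_{\q,j},\beta_{\q,j})$ with the following properties.
\begin{enumerate}
\item[$(i)$] The components above $V$ can be indexed independently of $j$, in such a way that the field and the class of each component do not depend on $j$ and its point converges.
\item[$(ii)$] One of these components has field $E_\q$ and class $\beta_\q$, and its point converges to $x_\q$.
\item[$(iii)$] All other places of $E_{\q,j}$ are harmless.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be the place below $\q$. Since $x_\q$ lifts to $Y_N(K_q)$, there is a $K$-embedding $K'\to K_q$ under which $[x_\q-y_0]\in N\Pic(Y_{K_q})$. Let $\mathfrak p$ be the corresponding prime of $K'$. Since $x_\q$ lifts to $Y_H(K_q)$, the place $q$ splits completely in $H$. So $\mathfrak p$ has a generator congruent to $1$ modulo $\mathfrak m$. Proposition \ref{single}, applied to $K'$, $\mathfrak p$ and $\gamma=\beta_\q$, gives an extension $k'$ of $K'$, a place $\mathfrak P$ and a class $\beta'\in H^1(k',M)$.

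Now apply Proposition \ref{move} to the curve $Y_{k'}$, the constant class $\beta'$, the divisor $D=y_0$ and the set of places of $k'$ above $V$. We take $D_{\mathfrak P}=x_\q$, and $D_w=y_0$ at the other places $w$ of this set. We get a sequence of closed points whose localizations converge to the fixed divisors $D_w+R_w$, and we mark them with the restrictions of $\beta'$. Then $(i)$ and $(ii)$ hold. The places not above $\mathfrak P$ are harmless by the properties of $\beta'$. The remaining places above $\mathfrak P$ correspond to the points of $R_{\mathfrak P}$, where the class is zero.
\end{proof}

\begin{prop}\label{glue}
There are a marked point $(L,y,\alpha)$ and distinct places $w_1,\ldots,w_r$ of $L$ such that $L_{w_i}\cong F_i$, the point $y_{w_i}$ is as close to $y_i$ as we wish, $\alpha_{w_i}=b_i$, and all other places of $L$ are harmless.
\end{prop}

\begin{proof}
We first place our marked points on one curve. Let $Z$, $Z^\circ$ and $\tau$ be as in Notation \ref{GS}, and put $W=Y\times Z$ and $W^\circ=Y\times Z^\circ$. Consider the components above $V-S$ of $(E,x,\beta)$ and of the sequences in Lemma \ref{fill}. For $\q\in Q$ we say that the component of $(E,x,\beta)$ at $\q$ and the component in part $(ii)$ of that lemma form a \emph{matched pair}. They have the same field and the same class.

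For each component above $q\in V-S$, with field $F$, choose a point of $Z^\circ(F)$ at which $\tau$ takes the value prescribed by that component. We use the same point for the two members of a matched pair, and otherwise we make a general choice. Then each point has residue field $F$ over $K_q$, and there are no other coincidences. (These are dense Zariski open conditions on a product of Weil restrictions of projective spaces.) By Lemma \ref{approx} there are points $u_j\in Z^\circ(E)$ and $u_{\q,j}\in Z^\circ(E_{\q,j})$, with $\tau(u_j)=\beta$ and $\tau(u_{\q,j})=\beta_{\q,j}$, whose localizations converge to the chosen points. We may arrange that the two localizations belonging to a matched pair are distinct for every $j$.

For large $j$ the points $(x,u_j)$ and $(x_{\q,j},u_{\q,j})$ define distinct closed points of $W^\circ$, with residue fields $E$ and $E_{\q,j}$. Their unions $\xi_j$ satisfy the hypothesis of Proposition \ref{curve} for the set $V-S$. So for some large $j$ these closed points, which we now denote by $z_0$ and $z_\q$, lie on a curve $X\subseteq W^\circ$ with the following property: if $P$ in $z_0\otimes K_q$ and $P'$ in $z_\q\otimes K_q$ form a matched pair, then $[P-P']\in N\Pic(X_{K_q})$. Consequently
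\begin{equation}\label{cancel}
[P+(N-1)P']\in N\Pic(X_{K_q}).
\end{equation}

We equip $X$ with the pull-back of $\tau$ and put
$$D=z_0+(N-1)\sum_{\q\in Q}z_\q.$$
The values of $\tau$ at the points of $D$ are unramified away from $V$. For $v\in V$ we obtain a reduced divisor $D_v$ from $D\otimes K_v$ in two steps. First we delete the divisors $P+(N-1)P'$ of all matched pairs above $v$. Then we replace each remaining multiple point by the same number of distinct points close to it. The second step changes neither the residue fields nor the values of $\tau$. It does not change the divisor class modulo $N$ either, because over any finite extension $F$ of $K_v$ the multiples of $N$ form an open subgroup of the $F$-points of the Jacobian of $X$. Together with (\ref{cancel}) this gives $[D-D_v]\in N\Pic(X_{K_v})$.

Proposition \ref{move} now provides a closed point $z\in X$. Let $L$ be its residue field, let $y$ be its image in $Y(L)$, and let $\alpha=\tau(z)$. The class $\alpha$ is unramified away from $V$. Its components above $v\in V$ have the same fields and classes as the points of $D_v+R_v$. All of these are harmless, except possibly the $r$ components coming from the places $w_i$ of $E$, and those have the required form by part $(i)$ of Lemma \ref{seed}.
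\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
Let $(L,y,\alpha)$ be as in Proposition \ref{glue} and let $c\in H^1(L,TJ)$. Take the cup product, under the Weil pairing, of $c$ modulo $n^2$ with the $a$-th coordinate of $\alpha$. This is a Brauer class over $L$. Its invariant at a harmless place is zero: above $S$ the class $\alpha$ vanishes, and elsewhere both classes are unramified, by part $(i)$ of Lemma \ref{basic}. By the compatibility of the Weil pairings of levels $n$ and $n^2$, its invariant at $w_i$ is the local pairing of $c_{w_i}$ modulo $n$ with $b_i^{(a)}$. The sum of all invariants is zero. Hence the tuple $(c_{w_i}\bmod n)_i$ annihilates $\Lambda^\perp$, and so it lies in $\Lambda$.

This proves the theorem with $s\in H^1(\mathcal Y,J[n])$ in place of $s\in H^1(Y,TJ)$. The groups $H^1(\mathcal Y,J[n^k])$ are finite. So for large $k$ the image of $H^1(\mathcal Y,J[n^k])$ in $H^1(\mathcal Y,J[n])$ is equal to the image of $\varprojlim_kH^1(\mathcal Y,J[n^k])$. The restriction to $Y$ of a class in this image lifts to $H^1(Y,TJ)$. It is therefore enough to apply what we have proved to such a power $n^k$, with the same set $S$, and to reduce modulo $n$.
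\end{proof}

\section{Cohomology classes with values on a curve}

From now on $C$ and $J$ are as in Definition \ref{obs}. We identify the regular differentials on a curve with those on its Jacobian, and we fix a basis $\omega_1,\omega_2,\ldots$ of $H^0(C,\Omega^1)$.

\begin{lemma}\label{forms}
Over any extension of $K$ the function field of $C$ is generated by the functions $\omega_i/\omega_1$ and $d(\omega_2/\omega_1)/\omega_1$. In particular a non-constant morphism from a curve to $C$ is determined by its pull-back map on regular differentials.
\end{lemma}

\begin{proof}
If $C$ is not geometrically hyperelliptic, then the canonical map is an embedding. Otherwise the $\omega_i/\omega_1$ generate the fixed field of the hyperelliptic involution, and this involution changes the sign of the non-zero function $d(\omega_2/\omega_1)/\omega_1$.
\end{proof}

\begin{prop}\label{algebraic}
Let $Y$ be a curve over $K$. Suppose that there is an $s\in H^1(Y,TJ)$ such that $s(y)\in\delta(C(F))$ for every local field $F$ and every $y\in Y(F)$. Then either $C$ is not obstructed over $K$, or there is a non-constant morphism $Y\to C$ over $K$.
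\end{prop}

\begin{proof}
Let $A$ be the Jacobian of $Y$ and let $\phi\in\Hom_K(A,J)\otimes\widehat\Z$ be the geometric part of $s$. First assume that $\phi=0$, so that $s\in H^1(K,TJ)$. For a finite place $v$ choose a finite Galois extension $F$ of $K_v$ with $Y(F)\neq\emptyset$. The restriction of $s_v$ to $F$ is $\delta(P)$ for some $P\in C(F)$. As $\delta$ is injective, $P$ is Galois invariant, so $P\in C(K_v)$. By part $(ii)$ of Lemma \ref{basic} we get $s_v=\delta(P)$. Hence $C$ is not obstructed over $K$.

Now assume that the $\ell$-component of $\phi$ is non-zero for some prime $\ell$. The map
$$\Hom_K(A,J)\otimes\Q_\ell\longrightarrow\Hom_K(\Lie A,\Lie J)\otimes_\Q\Q_\ell=\prod_{v|\ell}\Hom_K(\Lie A,\Lie J)\otimes_KK_v$$
is injective, so there is a place $v|\ell$ at which the image $\phi_v$ of this component is non-zero. Let $\phi_v^*:H^0(C_{K_v},\Omega^1)\to H^0(Y_{K_v},\Omega^1)$ be its transpose.

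Define a map of sets $f:Y(\overline K_v)\to C(\overline K_v)$ by $\delta(f(y))=s(y)$. By Lemma \ref{difference} we have
\begin{equation}\label{affine}
f(y)-f(y')=\phi([y-y'])
\end{equation}
in $J(\overline K_v)$. Let $F$ be a finite extension of $K_v$ with $Y(F)\neq\emptyset$. On a small open pro-$\ell$ subgroup of $A(F)$ we have $\log\circ\,\phi=\phi_v\circ\log$. So the homomorphism $\phi:A(F)\to J(F)$ is $F$-analytic, with differential $\phi_v$. By (\ref{affine}) the map $f:Y(F)\to C(F)$ is $F$-analytic too, and $f^*\omega_i=\phi_v^*\omega_i$ for all $i$.

Because $\phi_v^*\neq0$, the derivative of $f$ vanishes at only finitely many points. At any other point $y$ the map $f$ embeds $F(C)$ in the field of germs of meromorphic functions at $y$. It sends the generators in Lemma \ref{forms} to
$$\phi_v^*\omega_i/\phi_v^*\omega_1\quad\text{and}\quad d(\phi_v^*\omega_2/\phi_v^*\omega_1)/\phi_v^*\omega_1,$$
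which are rational functions on $Y_F$. Hence $f$ agrees near $y$ with a non-constant morphism $h:Y_F\to C_F$ such that $h^*=\phi_v^*$. By Lemma \ref{forms} the morphism $h$ over $\overline K_v$ depends neither on $y$ nor on $F$. By continuity $f=h$ on all of $Y(\overline K_v)$.

The classes $[y-y']$ generate $A(\overline K_v)$, so (\ref{affine}) shows that $h_*$ and $\phi$ agree on this group. Restricting to torsion points we see that $h_*$ induces $\phi$ on Tate modules. By the theorem of de Franchis there are only finitely many non-constant morphisms from $Y$ to $C$ over $\overline K_v$, so $h$ is defined over $\overline K$. Let $\sigma\in\Gamma_K$. Since $\phi$ is $\Gamma_K$-equivariant, $({}^\sigma h)_*$ and $h_*$ agree on Tate modules, and hence they are equal. So ${}^\sigma h$ and $h$ have the same effect on regular differentials, and ${}^\sigma h=h$ by Lemma \ref{forms}. Thus $h$ is defined over $K$.
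\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main3}]
There is nothing to prove when $\dim U=0$. Next assume that $\dim U=1$. After shrinking $U$ we may suppose that it is an open subset of a curve $Y$. Assume for a contradiction that $C$ is not obstructed over any $L$ with $U(L)\neq\emptyset$.

Given $n\geq1$ and finitely many points $y_i\in Y(F_i)$ over local fields, consider the set of those $s\in H^1(Y,TJ)$ for which each $s(y_i)$ lies in $\delta(C(F_i))$ modulo $n$. This set is closed, and we claim that it is non-empty. By adding a point we may assume that $y_1\in U(F_1)$. Let $L$, $y$ and $w_i$ be given by Theorem \ref{main4}. As $y$ is close to $y_1$, we have $y\in U(L)$. By our assumption there is a $c\in H^1(L,TJ)$ with $c_{w_i}\in\delta(C(F_i))$ for all $i$, and the claim follows from part $(ii)$ of that theorem.

These closed sets form a filtered family in the compact group $H^1(Y,TJ)$, so they have a common element $s$. Since $\delta(C(F))$ is compact, $s$ satisfies the hypothesis of Proposition \ref{algebraic}. Both conclusions of that proposition are excluded by the hypotheses of the theorem, so we have reached a contradiction.

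Finally let $d=\dim U\geq2$. We may assume that $U$ is affine. We have $C(K(U))=\emptyset$, because a non-dominant rational map from $U$ to $C$ would give a point of $C(K)$. By Bertini's irreducibility theorem a general linear projection $U\to\mathbb A^{d-1}$ has geometrically integral generic fibre of dimension one. Its smooth projective model spreads out to a family of curves $\mathcal Y\to B$ over a dense open $B\subseteq\mathbb A^{d-1}$, whose fibres are birational to those of $U$. Let $\mathcal M\to B$ be the scheme of non-constant morphisms from the fibres of $\mathcal Y$ to $C$. It is of finite type, since the Riemann--Hurwitz formula bounds the degrees, and it has finite fibres by the theorem of de Franchis. Its generic fibre has no rational point. So after shrinking $B$ the scheme $\mathcal M_{\mathrm{red}}$ is finite \'etale over $B$ and has no component of degree one. By Hilbert's irreducibility theorem there is a $b\in B(K)$ with $\mathcal M_b(K)=\emptyset$. We conclude by applying the one-dimensional case to an open subset of $\mathcal Y_b$ which maps to $U$.
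\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We construct a tower $K=K_0\subseteq K_1\subseteq\cdots$ of number fields over which $C$ is obstructed. Once $K_i$ is defined we list the varieties over $K_i$, up to isomorphism, as $U_{i,0},U_{i,1},\ldots$. Fix an enumeration of the pairs $(i,j)$ in which the $m$-th pair has $i\leq m$. At stage $m$ we consider the base change $U$ of the corresponding $U_{i,j}$ to $K_m$. If $U$ admits a dominant rational map to $C$ over $K_m$, then we put $K_{m+1}=K_m$. Otherwise Theorem \ref{main3} gives a finite extension $K_{m+1}$ over which $C$ is obstructed and $U$ has a point.

Let $F$ be the union of the $K_m$. Then $C(F)=\emptyset$. Let $Y$ be a variety over $F$ with no dominant rational map to $C$. Every non-empty open subset of $Y$ is the base change of some $U_{i,j}$, and this variety has no dominant rational map to $C$ over any $K_m$ with $m\geq i$. So it has an $F$-rational point.
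\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Choose a prime $p\geq5$ with $(p-2)(p-3)/2>g$, and let $C$ be the plane curve
\begin{equation}\label{fermat}
x^{p-1}+y^{p-1}+z^{p-1}=0
\end{equation}
over $\Q$. Its genus is $(p-2)(p-3)/2$ and it has good reduction at $p$. On non-zero vectors over $\mathbb F_p$ the left hand side only takes the values $1$, $2$ and $3$, so $C(\Q_p)=\emptyset$. By Lang's theorem and Hensel's lemma $\Pic^1_C$ has a point over the Henselization of $\Q$ at $p$, and hence over a number field $K\subset\Q_p$. This field has $\Q_p$ as a completion, so $C$ is obstructed over $K$. Let $F$ be given by Theorem \ref{main2}. It is not PAC, since $C(F)=\emptyset$.

Neither a rationally connected variety nor an abelian variety dominates a curve of genus at least two, which gives $(i)$. A dominant rational map from a smooth projective variety $Y$ to $C$ induces an injection $H^0(C_F,\Omega^1)\to H^0(Y,\Omega^1)$, which gives $(ii)$. A curve with an $F$-rational point does not map to $C$, so $F$ is large.

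It remains to find zero-cycles of degree one. Let $Y$ be a curve over $F$. By $(i)$ the torsor $\Pic^1_Y$ has a rational point, and so does every Severi--Brauer variety. Hence the Brauer group of $F$ is zero and $Y$ has a divisor of degree one, which can be moved off any finite set. By Bertini's theorem every variety of positive dimension contains a dense open subset of some curve, so it has a zero-cycle of degree one.
\end{proof}

\section{A decidable example}

Let $C$ be the curve (\ref{fermat}), and let $K$ be as in the proof above. We will use two results of Johnson and Ye \cite{JY}: the theory of fields of characteristic zero over which $C$ has no point admits a model companion $C\mathrm{XF}$, and $C\mathrm{XF}$ is recursively axiomatizable. The models of $C\mathrm{XF}$ are the existentially closed members of this class of fields.

\begin{prop}\label{ec}
Every field $F$ satisfying the conclusion of Theorem \ref{main2} is a model of $C\mathrm{XF}$.
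\end{prop}

\begin{proof}
Let $E$ be an extension of $F$ of finite degree $d\geq2$, and let $Y$ be the Weil restriction of $C_E$ to $F$. Over $\overline F$ it becomes $C^d$. By the theorem of de Franchis a dominant rational map from $C^d$ to $C$ depends on exactly one of the $d$ coordinates. As $\Gamma_F$ permutes the coordinates transitively, no such map is defined over $F$. So $C(E)=Y(F)\neq\emptyset$.

Now let $F'$ be an extension of $F$ with $C(F')=\emptyset$. By the above $F$ is algebraically closed in $F'$. So the spectrum of any finitely generated $F$-subalgebra of $F'$ is a variety. It admits no rational map to $C$, and hence it has an $F$-rational point. This means that $F$ is existentially closed in $F'$.
\end{proof}

\begin{lemma}\label{semi}
There is an algorithm which, given a finite extension $L$ of $K$, halts if and only if $C$ is obstructed over $L$.
\end{lemma}

\begin{proof}
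The curve $C$ has good reduction away from $p-1$. Let $H_n$ be the finite group of classes in $H^1(L,J[n])$ which are unramified at the finite places not dividing $n(p-1)$. Say that $c\in H_n$ \emph{fails} if there is a finite place $w$ such that $c_w$ is not in $\delta(C(L_w))$ modulo $n$.

If all elements of some $H_n$ fail, then $C$ is obstructed over $L$ by part $(i)$ of Lemma \ref{basic}. Conversely assume that $C$ is obstructed over $L$. By the compactness of $H^1(L,TJ)$ there is an $n$ such that the reduction modulo $n$ of every class in this group fails. For large $k$ the image of $H_{n^k}$ in $H_n$ consists of such reductions, as in the proof of Theorem \ref{main4}. So all elements of $H_{n^k}$ fail.

A class $c$ fails at $w$ exactly when the twist by $c$ of the cover $[n]^{-1}(C)\to C$ has no $L_w$-point. The finitely many twists by elements of $H_n$ can be listed, and their local solubility can be tested, as in the usual computation of a Selmer set (see section 5 of \cite{St}). The algorithm searches through all $n$ and $w$.
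\end{proof}

\begin{thm}\label{dec}
The field $F$ in Theorem \ref{main1} can be chosen so that its first-order theory is decidable.
\end{thm}

\begin{proof}
We carry out the construction in the proof of Theorem \ref{main2} effectively. It is enough to list the affine varieties, and this can be done because geometric integrality is decidable. At stage $m$ we run two searches in parallel. The first looks for a dominant rational map from $U$ to $C$ over $K_m$. The second looks for a finite extension $L$ of $K_m$, together with a point of $U(L)$, such that the algorithm of Lemma \ref{semi} halts on $L$. By Theorem \ref{main3} one of the searches succeeds. We put $K_{m+1}=K_m$ or $K_{m+1}=L$ accordingly.

The resulting field $F$ is the union of a computable tower of number fields, so its atomic diagram is recursively enumerable. By Proposition \ref{ec} it is a model of $C\mathrm{XF}$. Since $C\mathrm{XF}$ is model complete, its union with this diagram is a complete theory. That theory is recursively axiomatizable, and hence decidable.
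\end{proof}

\end{document}
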